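\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=red]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\TCD}{\mathrm{TCD}}
\newcommand{\RCD}{\mathrm{RCD}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}

\title[Unrectifiable spacetimes]{Unrectifiable spacetimes with non-negative timelike Ricci curvature: Projective metrics, Dimension and Blow-ups}
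\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An $\RCD(K,N)$ space is rectifiable, has Euclidean tangents almost everywhere, and has a constant integer dimension. Infinitesimally Minkowskian spacetimes with the timelike curvature-dimension condition have been proposed as the Lorentzian counterpart of these spaces. We show that none of these structural properties carries over, even under global hyperbolicity and timelike non-branching. For every $n\geq 3$ and $n-1<D<n$ we construct such a $\TCD(0,n)$ spacetime which is purely unrectifiable and which, at almost every point, has dimension $D$ and no Minkowskian blow-up. On the way we show that every solution of Hilbert's fourth problem in the plane gives rise to a $\TCD(0,n)$ spacetime.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A metric measure space is called \textit{$k$-rectifiable} if almost all of it is covered by countably many Borel sets, each with a bi-Lipschitz map into $\R^k$ that sends the measure to an absolutely continuous one. Cheeger and Colding \cite{CC} proved that limits of manifolds with a lower Ricci curvature bound are made of such pieces. Lott and Villani \cite{LV} and Sturm \cite{St} then used optimal transport to define lower Ricci bounds on metric measure spaces. Adding infinitesimal Hilbertianity, which excludes Finsler geometry, gives the $\RCD(K,N)$ spaces \cite{AGS,Gi15}. Their structure is described by the following theorem.

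\begin{thm}\label{t:RCD}
Let $X$ be an $\RCD(K,N)$ space with $N<\infty$. There is an integer $k$ such that $X$ is $k$-rectifiable and has $\R^k$ as its only tangent at almost every point.
\end{thm}

Gigli, Mondino and Rajala \cite{GMR} found one Euclidean tangent at almost every point. Mondino and Naber \cite{MN} proved uniqueness and built the charts. Absolute continuity is due to \cite{DMR,GP,KM}, and the constancy of $k$ to Bru\`e and Semola \cite{BS}. For non-collapsed spaces, Li \cite{Li} has recently obtained rectifiability from the measure contraction property alone.

A parallel theory is being developed for general relativity. Kunzinger and S\"amann \cite{KS} introduced Lorentzian length spaces. Following the smooth results of McCann \cite{Mc} and Mondino and Suhr \cite{MSu}, Cavalletti and Mondino \cite{CM} defined the timelike curvature-dimension condition $\TCD^e_q(K,N)$; see also \cite{Br}. This condition admits Finsler spacetimes \cite{BO}. To exclude them, Beran, Braun, Calisti, Gigli, McCann, Ohanyan, Rott and S\"amann \cite{Oct} introduced \textit{infinitesimal Minkowskianity}, and they proposed the infinitesimally Minkowskian $\TCD$ spaces as the analogue of $\RCD$ spaces. Causally simple continuous Lorentzian metrics are infinitesimally Minkowskian \cite{Ry}. Lorentzian versions of Hausdorff dimension \cite{McS}, of Gromov--Hausdorff convergence \cite{MiS,MoS} and of blow-ups \cite{MoS} are also available.

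The basic structural question about this class is whether Theorem \ref{t:RCD} has a counterpart in it. To our knowledge, no part of this question has been decided.

\subsection{New results}

We answer every part in the negative. The examples satisfy the causality and non-branching hypotheses usually imposed in the theory. The terms below are defined in Sections \ref{s:def1} and \ref{s:def2}.

\begin{thmx}\label{t:A}
Let $n\geq 3$ be an integer and $n-1<D<n$. There is a measured Lorentzian space $X$, homeomorphic to $\R^n$, with the following properties.
\begin{enumerate}
\item $X$ is globally hyperbolic, geodesic, regular and timelike non-branching. Its time separation is continuous and its timelike geodesics are complete.
\item $X$ satisfies $\TCD^e_q(0,n)$ for every $q\in(0,1)$.
\item $X$ is infinitesimally Minkowskian.
\item $X$ has dimension $D$ at almost every point.
\item $X$ is purely unrectifiable.
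\item At almost every point, $X$ has no Minkowskian blow-up.
\end{enumerate}
\end{thmx}

Thus every non-integer $D>2$ occurs. The dimension need not be constant either.

\begin{thmx}\label{t:B}
Let $n\geq 3$ and $n-1<D<D'<n$. There is a space satisfying (1)--(3) of Theorem \ref{t:A} which has dimension $D$ almost everywhere in one non-empty open set, and dimension $D'$ almost everywhere in another.
\end{thmx}

\subsection{Curvature and infinitesimal Minkowskianity}\label{s:def1}

A \textit{measured Lorentzian space} is a Lorentzian pre-length space $(X,\dist,\ll,\leq,\tau)$ in the sense of \cite{KS}, with $\dist$ proper, together with a Radon measure $\mm$ of full support. We write $J(z,z')=\{w:z\leq w\leq z'\}$. A \textit{timelike geodesic} is a curve with $\tau(\gamma_s,\gamma_t)=c(t-s)$ for $s<t$ and some $c>0$. The space is \textit{regular} if maximizing curves between chronologically related points contain no null piece.

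\begin{defn}\label{d:TCD}
Let $q\in(0,1)$. A coupling $\pi$ of probability measures $\mu_0,\mu_1$ is \textit{optimal} if it is concentrated on $\ll$, and $\int\tau^q\,d\pi$ is finite and maximal among couplings concentrated on $\leq$. The $q$-th root of this maximum is $\ell_q(\mu_0,\mu_1)$. The condition $\TCD^e_q(0,N)$ holds if any $\mu_0,\mu_1$ of finite entropy with an optimal coupling are joined by an $\ell_q$-geodesic along which $\exp(-\Ent(\mu_t)/N)$ is concave. Here $\Ent(\rho\mm)=\int\rho\log\rho\,d\mm$.
\end{defn}

The next notions are from \cite{Oct}. A \textit{causal function} is a measurable monotone map $f\colon X\to[-\infty,\infty]$. An increment $f(z')-f(z)$, with $z\leq z'$, is read as $+\infty$ if either value is infinite. A \textit{causal path} is a left-continuous monotone map $\gamma\colon[0,1]\to X$. Its speed $|\dot\gamma_t|=\lim_{h\downarrow0}\tau(\gamma_t,\gamma_{t+h})/h$ exists for almost every $t$. A \textit{test plan} is a probability measure $\Pi$ on causal paths under which the law of $\gamma_t$ is at most $C\mm$, for some $C$ and all $t$.

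\begin{defn}
A Borel function $G\geq0$ is a \textit{weak subslope} of $f$ if
\[
\int \big(f(\gamma_1)-f(\gamma_0)\big)\,d\Pi\geq\iint_0^1G(\gamma_t)|\dot\gamma_t|\,dt\,d\Pi
\]
for every test plan $\Pi$. The largest one, up to null sets, is denoted by $|df|$. The space is \textit{infinitesimally Minkowskian} if, for all causal $f$ and $g$,
\begin{equation}\label{e:parallelogram}
2|df|^2+2|d(f+g)|^2=|dg|^2+|d(2f+g)|^2\qquad\mm\text{-a.e.}
\end{equation}
\end{defn}

\subsection{Dimension, rectifiability and blow-ups}\label{s:def2}

\begin{defn}
$X$ has \textit{dimension $D$ at $z$} if $\mm(J(\gamma_{-r},\gamma_r))=r^{D+o(1)}$ as $r\to0$, for every timelike geodesic with $\gamma_0=z$.
\end{defn}

Since our results are negative, we ask as little as possible of charts and blow-ups. A chart only has to respect the causal order up to a change of the cones.

\begin{defn}\label{d:chart}
Let $E\subseteq X$ be Borel and $k\geq0$. A Borel map $\vp=(\vp^0,\vp')\colon E\to\R\times\R^k$ is a \textit{causal chart} if $\vp_\#(\mm|_E)$ is absolutely continuous and there is $L\geq1$ such that, for all $z,z'\in E$,
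\begin{align}
\vp^0(z')-\vp^0(z)>L|\vp'(z')-\vp'(z)|\ &\Longrightarrow\ z\leq z',\label{e:chart1}\\
z\ll z'\ &\Longrightarrow\ L(\vp^0(z')-\vp^0(z))\geq|\vp'(z')-\vp'(z)|.\label{e:chart2}
\end{align}
$X$ is \textit{purely unrectifiable} if the domain of every causal chart is $\mm$-null.
\end{defn}

A strongly causal Lorentzian manifold with continuous metric is covered by causal charts. Absolute continuity cannot be left out: for any time function $T$, the map $(T,T)$ into a null line satisfies both implications with $L=1$.

\begin{defn}\label{d:blowup}
$X$ has a \textit{Minkowskian blow-up at $z$} if there are points $z_k^+\gg z$ with $\tau_k=\tau(z,z_k^+)\to0$, a compact subset $K$ of a Minkowski space of some dimension, and maps $h_k\colon J(z,z_k^+)\to K$ such that
\[
\sup_{w,w'\in J(z,z_k^+)}\big|\tau_k^{-1}\tau(w,w')-\tau_K(h_k(w),h_k(w'))\big|\to0.
\]
Here $\tau_K$ is the Minkowski time separation.
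\end{defn}

The diamonds may be arbitrarily boosted, and $h_k$ need not be almost surjective. The condition is therefore weaker than convergence of the rescaled diamonds to a Minkowski diamond in the sense of \cite{MiS}.

\subsection{Projective metrics}

Hilbert's fourth problem asks for the metrics whose geodesics are straight lines. We call a continuous metric $d$ on $\R^2$ \textit{projective} if its balls are bounded and
\[
d(p,p')+d(p',p'')=d(p,p'')\iff p'\in[p,p''].
\]
Write points of $\R^n$ as $z=(p,v,y)$, with $p=(u,x)\in\R^2$, $v\in\R$ and $y\in\R^{n-3}$. For a pair $z,z'$ put $\Delta u=u'-u$, and so on.

\begin{defn}
$X_d$ is $\R^n$ with Lebesgue measure $\mm$, where $z\leq z'$ means
\[
\Delta u\geq0,\qquad \Delta v\geq d(p,p'),\qquad 2\Delta u\,(\Delta v-d(p,p'))\geq|\Delta y|^2.
\]
For such pairs we set
\[
\tau(z,z')^2=2\Delta u\,(\Delta v-d(p,p'))-|\Delta y|^2,
\]
and otherwise $\tau=0$. We write $z\ll z'$ if $\tau(z,z')>0$.
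\end{defn}

This is the Eisenhart lift \cite{Ei,Mi} of a mechanical system, with $d$ in the role of the action. Its curvature does not depend on $d$ at all.

\begin{thmx}\label{t:C}
For every projective metric $d$, the space $X_d$ satisfies (1) and (2) of Theorem \ref{t:A}.
\end{thmx}

\subsection{Other remarks}

Pan and Wei \cite{PW} constructed Ricci limit spaces of non-integer Hausdorff dimension. There the fractional behaviour is confined to a null set, as Theorem \ref{t:RCD} requires. Magnabosco \cite{Ma} constructed a $\mathrm{CD}$ space of non-constant dimension, which is highly branching and not infinitesimally Hilbertian.

Our examples are collapsed, in the sense that $D<n$. We do not know whether a non-collapsing hypothesis restores rectifiability, as it does in \cite{Li}. The dimension used here is a pointwise property of $\mm$. We do not compute the global geometric dimension of \cite{McS}.

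\subsection{Structure of the paper and outline of the proof of Theorem \ref{t:A}}

Section \ref{s:prelim} describes the geodesics of $X_d$ and proves (1). In Section \ref{s:TCD} we prove (2), and hence Theorem \ref{t:C}. The point is that for smooth $d$ the Jacobi fields of $X_d$ are affine in a volume preserving frame. The resulting inequality has no error term, so it survives approximation.

We then take $d$ from Busemann's construction \cite{Bu}, using singular measures on countably many families of parallel lines. Along almost every path of a test plan, $d$ has derivative zero. The first order calculus therefore sees only an $(n-1)$-dimensional Minkowski space, which gives (3) in Section \ref{s:Mink}. At each positive scale, however, $d$ is still present. In Section \ref{s:dim} we choose the measures so that this contributes the fraction $D-(n-1)$ to the dimension, proving (4). Section \ref{s:unrect} shows that a chart would force $D$ to be an integer, which gives (5). In Section \ref{s:blow} we prove (6) by showing that geodesics almost branch in every small diamond. Theorem \ref{t:B} is proved in Section \ref{s:example}.

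\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

We fix $n\geq3$ and $q\in(0,1)$. The letters $c$ and $C$ denote positive constants that may change between occurrences. For $s,t\in\R$, the interval between them is written $[s,t]$, whatever their order.

Let $\M=\R\times\R\times\R^{n-3}$ be Minkowski space in null coordinates $\xi=(a,b,\eta)$. Its closed future cone and its norm are
\[
\calC=\{a,b\geq0,\ 2ab\geq|\eta|^2\},\qquad \|\xi\|=\sqrt{2ab-|\eta|^2}.
\]
On $\calC$ we have $\|\xi+\xi'\|\geq\|\xi\|+\|\xi'\|$. If $\xi+\xi'$ is interior to $\calC$, equality holds only when $\xi$ and $\xi'$ are non-negative multiples of $\xi+\xi'$. For a covector $\omega=(\omega_a,\omega_b,\omega_\eta)$ that is non-negative on $\calC$,
\begin{equation}\label{e:dual}
\|\omega\|_*:=\inf_{\xi\in\operatorname{int}\calC}\frac{\omega(\xi)}{\|\xi\|}=\sqrt{2\omega_a\omega_b-|\omega_\eta|^2}.
\end{equation}

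\subsection{Causality and geodesics}

Let $d$ be projective and put
\[
\zeta(z,z')=(\Delta u,\ \Delta v-d(p,p'),\ \Delta y)\in\M.
\]
Then $z\leq z'$ means $\zeta\in\calC$, and in that case $\tau=\|\zeta\|$. For any three points,
\begin{equation}\label{e:cocycle}
\zeta(z,z'')=\zeta(z,z')+\zeta(z',z'')+(0,e,0),
\end{equation}
where $e=d(p,p')+d(p',p'')-d(p,p'')\geq0$. So $\leq$ is transitive and $\tau$ satisfies the reverse triangle inequality. Clearly $\tau$ is continuous and $\leq$ is closed.

As background metric and time function we take
\[
\dist(z,z')=|\Delta u|+|\Delta v|+|\Delta y|+d(p,p'),\qquad T=u+v.
\]
The metric is proper and induces the Euclidean topology. Its closed balls are denoted by $B(z,r)$. If $z\leq z'$, then $d(p,p')\leq\Delta v$ and $|\Delta y|\leq\Delta T$, so
\begin{equation}\label{e:time}
\Delta T\leq\dist(z,z')\leq3\Delta T.
\end{equation}

For $z_0\leq z_1$, let $b$ be the second coordinate of $\zeta(z_0,z_1)$. Let $p_t$ and $y_t$ be the affine interpolations, and define
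\begin{equation}\label{e:geodesic}
\gamma_t(z_0,z_1)=\big(p_t,\ v_0+d(p_0,p_t)+tb,\ y_t\big),\qquad t\geq0.
\end{equation}
For $t<0$ we use the same formula with $-d(p_0,p_t)$ in place of $d(p_0,p_t)$. Since $d$ is additive along lines,
\begin{equation}\label{e:affine}
\zeta(\gamma_s,\gamma_t)=(t-s)\zeta(z_0,z_1)\qquad\text{for } s\leq t.
\end{equation}
The whole curve is determined by its values at any two times.

\begin{lem}\label{l:between}
If $z_0\ll z_1$, $z_0\leq z\leq z_1$ and $\tau(z_0,z)+\tau(z,z_1)=\tau(z_0,z_1)$, then $z=\gamma_t(z_0,z_1)$ with $t=\tau(z_0,z)/\tau(z_0,z_1)$.
\end{lem}

\begin{proof}
Apply \eqref{e:cocycle}. Since $u_1>u_0$, a positive $e$ would make the reverse triangle inequality strict. Hence $e=0$, so $p\in[p_0,p_1]$, and the equality case in $\M$ gives $\zeta(z_0,z)=t\zeta(z_0,z_1)$. The first coordinate shows that $p=p_t$, and the others that $z=\gamma_t$.
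\end{proof}

\begin{prop}\label{p:causal}
$X_d$ satisfies (1) of Theorem \ref{t:A}.
\end{prop}

\begin{proof}
By \eqref{e:time}, $\leq$ is a partial order, causal curves in a compact set have bounded length, and the causal hull of a compact set is compact. So $X_d$ is globally hyperbolic. By \eqref{e:affine}, causally related points are joined by a maximizing curve, which is Lipschitz when parametrized by $T$. By Lemma \ref{l:between}, the curves \eqref{e:geodesic} are the only maximizers between chronologically related points. They have no null piece, do not branch, and are defined for all $t\in\R$.
\end{proof}

\subsection{Leaves}\label{s:leaves}

Let $H(u,x)$ be the distance $d((0,x),(u,x))$, taken with the sign of $u$. The map
\[
z\mapsto\big(x,\ (u,v-H(u,x),y)\big)\in\R\times\M
\]
is a measure preserving homeomorphism. We call the sets $\{x=\text{const}\}$ \textit{leaves}. For $\xi\in\M$ we write $z+\xi$ for translation within the leaf of $z$ in these coordinates. Translations preserve $\mm$, and
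\[
\zeta(z,z+\xi)=\xi\qquad\text{for }\xi\in\calC.
\]

\section{Projective metrics imply TCD$(0,n)$}\label{s:TCD}

\subsection{Main result}

Throughout this section $d$ is projective. For a coupling $\pi$ we write $\mu_t=(\gamma_t)_\#\pi$, and $\rho_t$ for its density if it has one.

\begin{thm}\label{t:pathwise}
Let $\pi$ be an optimal coupling of absolutely continuous measures, and let $0<t<1$. Then $\mu_t$ is absolutely continuous and, for $\pi$-a.e.\ $(z_0,z_1)$,
\begin{equation}\label{e:pathwise}
\rho_t(\gamma_t)^{-1/n}\geq(1-t)\rho_0(z_0)^{-1/n}+t\rho_1(z_1)^{-1/n}.
\end{equation}
\end{thm}

Theorem \ref{t:C} follows from this and Proposition \ref{p:causal}. Indeed, \eqref{e:affine} and the reverse triangle inequality for $\ell_q$ show that $(\mu_t)$ is an $\ell_q$-geodesic and that each $(\gamma_s,\gamma_t)_\#\pi$ is optimal. The quantity $\exp(-\Ent(\mu_t)/n)$ is the geometric mean of $\rho_t(\gamma_t)^{-1/n}$ with respect to $\pi$. Geometric means are superadditive, so \eqref{e:pathwise}, applied on each subinterval, gives concavity. Integrating \eqref{e:pathwise} also gives
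\begin{equation}\label{e:Renyi}
\calS(\mu_t)\geq(1-t)\calS(\mu_0)+t\calS(\mu_1),\qquad \calS(\rho\mm):=\int\rho^{1-1/n}\,d\mm.
\end{equation}

\subsection{Optimal couplings}

A non-zero measure $\pi'\leq\pi$, with $\pi$ optimal, is optimal after normalization. If we replace $\pi'$ inside $\pi$ by another optimal coupling of its marginals, the result is again optimal. Both facts are immediate from Definition \ref{d:TCD}.

\begin{lem}\label{l:noncross}
If $\pi$ is optimal and $0<t<1$, then $\gamma_t$ is injective on $\supp\pi\cap\{\tau>0\}$.
\end{lem}

\begin{proof}
Suppose $(z_0,z_1)$ and $(z_0',z_1')$ lie in this set, have time separations $l$ and $l'$, and have the same image. Passing through the common point and using concavity,
\[
\tau(z_0,z_1')^q+\tau(z_0',z_1)^q\geq(tl+(1-t)l')^q+(tl'+(1-t)l)^q\geq l^q+l'^q.
\]
If either inequality were strict, exchanging a little mass near the two pairs would improve $\pi$. So $l=l'$, and by Lemma \ref{l:between} the common point is $\gamma_t(z_0,z_1')$. A geodesic is determined by its values at two times, so $z_1'=z_1$, and then $z_0'=z_0$.
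\end{proof}

We say that $(\mu_0,\mu_1)$ is \textit{elementary} if the measures have bounded densities and are supported in compact sets $K_0,K_1$ with $K_0\times K_1\subseteq\{\tau>0\}$.

\subsection{Smooth metrics}

Suppose $d$ is smooth off the diagonal. Take $p_0,p_1$ with $u_0<u_1$, let $\sigma$ be the slope of the line through them, and put $\alpha=dx-\sigma\,du$. Differentiating the triangle inequality at a case of equality shows two things. The derivative of $d$ in one endpoint does not change when the other endpoint slides along the line without crossing it. Also, there are covectors $N_t$ at $p_t$ such that the variation of $d(p_s,p_t)$, for $s<t$, is
\[
N_t(\delta p_t)-N_s(\delta p_s).
\]
By the first fact, the mixed second derivative of $d$ at $(p_0,p_1)$ has the form
\begin{equation}\label{e:kappa}
\partial_{p_0}\partial_{p_1}d=-\kappa\,\alpha\otimes\alpha.
\end{equation}
The diagonals of the parallelogram with vertices $p_i$ and $p_i'=p_i+(0,h)$ cross, so
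\[
d(p_0,p_1')+d(p_0',p_1)\geq d(p_0,p_1)+d(p_0',p_1').
\]
Hence $\kappa\geq0$. We call $d$ \textit{twisted} if it is smooth off the diagonal and $\kappa>0$ for all such pairs.

The next proof follows the Jacobian method of \cite{CMS,Mc}.

\begin{lem}\label{l:smooth}
If $d$ is twisted and $(\mu_0,\mu_1)$ is elementary, then Theorem \ref{t:pathwise} holds.
\end{lem}

\begin{proof}
Along a timelike geodesic define linear maps $E_t\colon\R^n\to\M\times\R$ by
\[
E_t(\delta z)=\big(\delta u,\ \delta v-N_t(\delta p),\ \delta y,\ \alpha(\delta p)\big).
\]
They satisfy $|\det E_t|=1$. Varying the endpoints in \eqref{e:geodesic} gives
\[
\delta v_t-N_t(\delta p_t)=(1-t)\big(\delta v_0-N_0(\delta p_0)\big)+t\big(\delta v_1-N_1(\delta p_1)\big).
\]
Since $\delta p_t$ and $\delta y_t$ are affine in $t$, we obtain
\begin{equation}\label{e:Jacobi}
E_t\,\delta\gamma_t=(1-t)E_0\,\delta z_0+tE_1\,\delta z_1.
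\end{equation}

The cost is $\mathsf c(z_0,z_1)=\Lambda(\zeta(z_0,z_1))$, where $\Lambda(\xi)=\|\xi\|^q/q$. In the interior of $\calC$, the Hessian $D^2\Lambda$ is negative definite and $\partial_b\Lambda>0$. The variation of $\zeta$ is the $\M$-component of $E_1\delta z_1-E_0\delta z_0$. So by \eqref{e:kappa},
\begin{equation}\label{e:mixed}
\partial_{z_0}\partial_{z_1}\mathsf c=E_0^{\mathsf T}PE_1,\qquad P=(-D^2\Lambda)\oplus(\kappa\,\partial_b\Lambda),
\end{equation}
and $P$ is symmetric and positive definite.

Next we check that $z_1\mapsto\partial_{z_0}\mathsf c(z_0,z_1)$ is injective on $\{z_1\gg z_0\}$. We have
\[
-\partial_{z_0}\mathsf c=\partial_a\Lambda\,du+\partial_b\Lambda\,(dv-N_0)+\partial_\eta\Lambda\,dy.
\]
The coefficients of $dv$ and $dx$ determine $N_0(\partial_x)$. For fixed $p_0$ this is a function of $\sigma$, strictly increasing because $\kappa>0$. So $\sigma$ and $N_0$ are determined. Then so are $D\Lambda(\zeta)$, the vector $\zeta$ by strict concavity, and finally $z_1$. By \eqref{e:mixed} the inverse map is smooth.

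Kantorovich duality \cite{Vi} provides a continuous $\psi$ on $K_1$ such that
\[
\phi(z)=\max_{z_1\in K_1}\big(\mathsf c(z,z_1)-\psi(z_1)\big)
\]
is attained at $z_1$ whenever $(z,z_1)\in\supp\pi$. Near $K_0$ the function $\phi$ is locally semiconvex. By Alexandrov's theorem, for $\pi$-a.e.\ $(z,z_1)$,
\[
D\phi(z)=\partial_{z_0}\mathsf c(z,z_1),\qquad Q:=D^2\phi(z)-\partial_{z_0}^2\mathsf c(z,z_1)\geq0.
\]
Hence $\pi$ is induced by a map $Y$, which is a smooth function of $(z,D\phi(z))$ and so is approximately differentiable almost everywhere. Differentiating the first identity gives $Q=E_0^{\mathsf T}PE_1\,DY$. Therefore
\[
W:=E_1\,DY\,E_0^{-1}=P^{-1}(E_0^{-1})^{\mathsf T}QE_0^{-1}
\]
has real non-negative eigenvalues.

By \eqref{e:Jacobi}, the map $Y_t(z)=\gamma_t(z,Y(z))$ has Jacobian $\det((1-t)I+tW)$. For $t<1$ this is positive, and $Y_t$ is essentially injective by Lemma \ref{l:noncross}. The area formula shows that $\mu_t$ is absolutely continuous and that, $\mu_0$-a.e.,
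\[
\rho_0=(\rho_t\circ Y_t)\det((1-t)I+tW),\qquad \rho_0\leq(\rho_1\circ Y)\det W.
\]
Now \eqref{e:pathwise} follows from $\det((1-t)I+tW)^{1/n}\geq1-t+t(\det W)^{1/n}$.
\end{proof}

\subsection{Approximation}

We smooth a projective metric by averaging it; compare \cite{Po}.

\begin{lem}\label{l:good}
Every elementary pair has an optimal coupling for which all $\mu_t$ are absolutely continuous and \eqref{e:Renyi} holds.
\end{lem}

\begin{proof}
Let $\mathcal G$ be the group of orientation preserving similarities of $\R^2$, with a right Haar measure. Let $\chi_k$ be smooth probability densities on $\mathcal G$ whose supports shrink to the identity. Put
\[
d_k(p,p')=\int_{\mathcal G}d(gp,gp')\chi_k(g)\,dg+\frac{|p-p'|}{k}.
\]
These metrics are projective and converge locally uniformly to $d$. Every pair of distinct points is the image of a fixed pair under a unique $h\in\mathcal G$, which depends smoothly on the pair. The substitution $g\mapsto gh^{-1}$ therefore shows that the integral is smooth off the diagonal. It contributes $\kappa\geq0$ in \eqref{e:kappa}, and the Euclidean term contributes $\kappa>0$. So $d_k$ is twisted.

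For large $k$ the pair is elementary in $X_{d_k}$. Let $\pi_k$ be optimal there. By Lemma \ref{l:smooth}, its interpolants satisfy \eqref{e:Renyi} and have densities bounded by $\max(\|\rho_0\|_\infty,\|\rho_1\|_\infty)$. The costs and the maps $\gamma_t$ converge uniformly on $K_0\times K_1$. Hence a subsequence of $\pi_k$ converges weakly to an optimal coupling in $X_d$. The interpolants stay in a fixed compact set, and their densities converge weakly in $L^2$. The functional $\calS$ is concave and strongly continuous on such densities, so it is weakly upper semicontinuous. Thus \eqref{e:Renyi} passes to the limit.
\end{proof}

\subsection{Uniqueness and the proof of Theorem \ref{t:pathwise}}

Given $\mu_0$ and $\mu_1$, partition $\{\tau>0\}$ into countably many Borel sets $\Sigma_i$ with two properties. Each lies in a compact product contained in $\{\tau>0\}$, and $\rho_0(z_0)$ and $\rho_1(z_1)$ are bounded on it. For any coupling $\pi$ of $\mu_0$ and $\mu_1$, a non-zero measure below $\pi|_{\Sigma_i}$ then has elementary marginals, after normalization.

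The following argument is due to Gigli \cite{Gi12} in positive signature; see also \cite{CM}.

\begin{lem}\label{l:graph}
An optimal coupling of absolutely continuous measures is concentrated on a graph over each factor, and it is unique.
\end{lem}

\begin{proof}
Suppose $\pi$ is not concentrated on a graph over the first factor. Then there is a Borel set $G$ such that the restrictions of $\pi$ to $X\times G$ and to $X\times G^c$ have first marginals that are not mutually singular. The same holds after restricting them further to suitable $\Sigma_i$ and $\Sigma_j$. So there are a compact set $A$ with $\mm(A)>0$, a number $\delta>0$, and measures $\pi^1,\pi^2$ with $\pi^1+\pi^2\leq\pi$, such that both have first marginal $\delta\mm|_A$, both have elementary marginals, and their second marginals are mutually singular.

Replace $\pi^1$ and $\pi^2$ by the couplings of Lemma \ref{l:good}. These are mutually singular parts of an optimal coupling. By Lemma \ref{l:noncross}, the sets $A_t^1,A_t^2$ on which their interpolants have positive density are essentially disjoint. H\"older's inequality and \eqref{e:Renyi} give
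\[
\mm(A_t^l)\geq(1-t)^n\mm(A),\qquad l=1,2.
\]
As $t\to0$ both sets lie in shrinking neighbourhoods of $A$. Thus $2\mm(A)\leq\mm(A)$, a contradiction.

The map $(p,v,y)\mapsto(-p,-v,y)$ reverses the order and replaces $d$ by another projective metric, so the same holds over the second factor. Finally, the average of two optimal couplings is optimal. It lies on a graph, so the two coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pathwise}]
Let $\Sigma\subseteq\Sigma_i$ be Borel with $\pi(\Sigma)>0$. By Lemma \ref{l:graph}, the normalization of $\pi|_\Sigma$ is the coupling given by Lemma \ref{l:good} for its marginals. Taking $\Sigma=\Sigma_i$ and summing over $i$ shows that $\mu_t$ is absolutely continuous.

By Lemmas \ref{l:noncross} and \ref{l:graph}, the maps $\gamma_0,\gamma_t,\gamma_1$ are injective on a set of full $\pi$-measure. So for $s\in\{0,t,1\}$, the density of $(\gamma_s)_\#(\pi|_\Sigma)$ equals $\rho_s$ at $\gamma_s(z_0,z_1)$, for $\pi$-a.e.\ $(z_0,z_1)\in\Sigma$. Inequality \eqref{e:Renyi} for $\pi|_\Sigma$ is therefore the integral of \eqref{e:pathwise} over $\Sigma$. Since $\Sigma$ is arbitrary, \eqref{e:pathwise} follows.
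\end{proof}

\section{Singular metrics imply infinitesimal Minkowskianity}\label{s:Mink}

\subsection{Main result}

Let $s_1=0,s_2,s_3,\dots$ enumerate the rationals, and put
\[
\lambda_j(u,x)=x-s_ju,\qquad S_j=1+|s_j|.
\]

\begin{defn}\label{d:singular}
A \textit{singular metric} is a function
\begin{equation}\label{e:sum}
d(p,p')=\sum_{j\geq1}c_j\,\nu_j([\lambda_jp,\lambda_jp']),
\end{equation}
where $c_j>0$ and $\sum c_jS_j<\infty$. Each $\nu_j$ is a non-atomic singular measure on $\R$ of full support, with $\nu_j([k,k+1])=1$ for $k\in\Z$. We write $F_j$ for a distribution function of $\nu_j$.
\end{defn}

A singular metric is projective. Indeed, $|\nu_j(I)-|I||\leq2$ for every interval $I$. So the series converges locally uniformly, and its first two terms show that balls are bounded. Each term is additive along segments. If $p'\notin[p,p'']$, some line of rational slope strictly separates $p'$ from $[p,p'']$, and the corresponding term makes the triangle inequality strict.

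\begin{thm}\label{t:Mink}
If $d$ is a singular metric, then $X_d$ is infinitesimally Minkowskian.
\end{thm}

We use Fubini's theorem that a convergent series of non-decreasing functions can be differentiated term by term almost everywhere. In particular, for each $x$ the function $H(\cdot,x)$ of Section \ref{s:leaves} is a sum of non-decreasing singular functions. Hence
\begin{equation}\label{e:Hsing}
d((u,x),(u+h,x))=o(|h|)\qquad\text{for a.e.\ }(u,x).
\end{equation}

\subsection{Differentiation of causal functions}

\begin{lem}\label{l:diff}
Let $f$ be causal. At almost every $z$ where $f$ is finite, the restriction of $f$ to the leaf has a differential $\omega_f(z)\in\M^*$, non-negative on $\calC$. Moreover, as $z'\to z$,
\[
f(z')-f(z)=\omega_f(z)(\Delta u,\Delta v,\Delta y)+O(d(p,p'))+o(\dist(z,z')).
\]
\end{lem}

\begin{proof}
A real function on $\R^k$ that is non-decreasing in each coordinate is differentiable almost everywhere \cite{ChCr}. Apply this to $\arctan f$ on each leaf, using a basis of $\M$ contained in $\calC$. By monotonicity, differentiability can be tested on rational increments, so the set where it holds is measurable. This proves the first statement.

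Now suppose that \eqref{e:Hsing} also holds at $p$. Given $z'$, let $p''=(u',x)$ and
\[
\delta=d(p'',p')\leq d(p,p')+o(|\Delta u|).
\]
The points $z^\pm=(p'',v'\pm\delta,y')$ satisfy $z^-\leq z'\leq z^+$, so $f(z^-)\leq f(z')\leq f(z^+)$. They lie in the leaf of $z$, and
\[
z^\pm=z+\big(\Delta u,\ \Delta v\pm\delta+o(|\Delta u|),\ \Delta y\big).
\]
Expanding $f(z^\pm)$ gives the result.
\end{proof}

\begin{lem}\label{l:paths}
Let $\Pi$ be a test plan. For $\Pi$-a.e.\ path $\gamma=(p_t,v_t,y_t)$ and a.e.\ $t$, we have $d(p_t,p_{t+h})=o(|h|)$.
\end{lem}

\begin{proof}
Let $V_j(t)$ be the variation of $g_j(t)=F_j(\lambda_jp_t)$ on $[0,t]$. Since $d(p_s,p_t)\leq v_t-v_s$ for $s<t$, we have $\sum c_jV_j(1)\leq v_1-v_0<\infty$.

Choose a Borel set $Z_j\subseteq\R$ of full Lebesgue measure with $\nu_j(Z_j)=0$. Then $F_j(Z_j)$ is Lebesgue null. The law of $\gamma_t$ is absolutely continuous, so for $\Pi$-a.e.\ path we have $g_j(t)\in F_j(Z_j)$ for a.e.\ $t$. A function has derivative zero at almost every point where it is differentiable and takes values in a given null set \cite{SV}. So $V_j'=|g_j'|=0$ almost everywhere, and the same holds for the derivative of $\sum c_jV_j$. The increments of this sum dominate $d(p_t,p_{t+h})$.
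\end{proof}

\subsection{The maximal weak subslope}

\begin{proof}[Proof of Theorem \ref{t:Mink}]
Let $G_f=\|\omega_f\|_*$ where $f$ is finite, and $G_f=+\infty$ elsewhere. We claim that $|df|=G_f$.

Let $\Pi$ be a test plan. A path on which $f$ takes an infinite value has infinite increment, so consider the other paths. Along them $u$ and $v$ are monotone and $y$ has bounded variation. Thus $\xi_t=(\dot u_t,\dot v_t,\dot y_t)$ exists almost everywhere. By Lemma \ref{l:paths}, for almost every path and time,
\[
\zeta(\gamma_t,\gamma_{t+h})=h\xi_t+o(h),\qquad\dist(\gamma_t,\gamma_{t+h})=O(h)\qquad\text{as }h\downarrow0.
\]
So $\xi_t\in\calC$ and $|\dot\gamma_t|=\|\xi_t\|$. Lemma \ref{l:diff} and \eqref{e:dual} give
\[
(f\circ\gamma)'(t)=\omega_f(\gamma_t)(\xi_t)\geq G_f(\gamma_t)|\dot\gamma_t|.
\]
Since $f\circ\gamma$ is monotone, its increment is at least the integral of its derivative. So $G_f$ is a weak subslope.

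Conversely, let $G$ be a weak subslope, $\xi\in\operatorname{int}\calC$ and $r>0$. The paths $t\mapsto z+tr\xi$, with $z$ uniformly distributed in any set of positive finite measure, form a test plan. Hence
\[
f(z+r\xi)-f(z)\geq\|\xi\|\int_0^rG(z+s\xi)\,ds\qquad\text{for a.e.\ }z.
\]
Divide by $r$ and let $r\to0$ through rationals. By Lebesgue differentiation along lines, $\omega_f(\xi)\geq\|\xi\|G$ almost everywhere on $\{|f|<\infty\}$. A countable dense set of vectors $\xi$ then gives $G\leq G_f$, proving the claim.

Where $f$ and $g$ are finite, $\omega_{f+g}=\omega_f+\omega_g$ and $\omega_{2f+g}=2\omega_f+\omega_g$. Since $\|\cdot\|_*^2$ is a quadratic form, \eqref{e:parallelogram} holds there. Elsewhere both sides are infinite.
\end{proof}

\section{A singular metric of prescribed dimension}\label{s:dim}

\subsection{The measures}

Define $\beta>1$ by $D=n-1+1/\beta$.

For $0<\vartheta<1/3$, let $\nu^\vartheta$ be the $1$-periodic measure of mass one on $[0,1]$ that divides the mass of each ternary interval among its thirds in the proportions $(\vartheta,1-2\vartheta,\vartheta)$. The first and last weights agree, so adjacent ternary intervals of equal length have masses whose ratio is at most $1/\vartheta$. Hence $\nu^\vartheta$ is doubling, with a constant depending only on a lower bound for $\vartheta$. The ternary digits of Lebesgue-a.e.\ $t$ are equidistributed, and for such $t$,
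\begin{equation}\label{e:exponent}
\nu^\vartheta([t-r,t+r])=r^{\beta(\vartheta)+o(1)},\qquad \beta(\vartheta)=-\frac{\log(\vartheta^2(1-2\vartheta))}{3\log3}.
\end{equation}
The exponent takes every value in $(1,\infty)$. Since it exceeds $1$, the measure is singular.

Let $\nu_j$ be the measure of this family with exponent $\beta_j=\beta+1-1/j$. These exponents are bounded, so the doubling constants are too. Thus there is $\kappa_0=\kappa_0(\beta)>0$ such that, for all $j$ and all intervals $I'\subseteq I$,
\begin{equation}\label{e:doubling}
|I'|\geq|I|/128\ \Longrightarrow\ \nu_j(I')\geq\kappa_0\,\nu_j(I).
\end{equation}

\subsection{The weights}

We choose the $c_j$ so that, near almost every point, each family of lines outweighs all later ones. Put
\[
M_j(p,w)=c_j\,\nu_j([\lambda_jp-w,\lambda_jp+w]),\qquad R_i(p,w)=\max_{j<i}\frac{M_i(p,S_iw)}{M_j(p,w)}\quad(i\geq2).
\]

\begin{lem}\label{l:weights}
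There are $c_j>0$, with $c_1=1$ and $\sum c_jS_j<\infty$, such that almost every $p$ has the following properties.
\begin{enumerate}
\item $M_1(p,w)=w^{\beta+o(1)}$ as $w\to0$.
\item $R_i(p,w)\to0$ as $w\to0$, for each $i\geq2$.
\item There is $C_p$ such that $R_i(p,w)\leq C_p2^{-i}$ for all $i\geq2$ and $w>0$.
\end{enumerate}
\end{lem}

\begin{proof}
The first two properties follow from \eqref{e:exponent}, whatever the weights. For the third, choose $1<a_1<\beta_1<a_2<\beta_2<\cdots$ and let
\[
K_j(t)=\sup_{0<r\leq1}\frac{r^{a_{j+1}}}{\nu_j([t-r,t+r])}+\sup_{r>0}\frac{\nu_j([t-r,t+r])}{r^{a_j}}.
\]
This function is periodic, at least $2$, and finite almost everywhere. Choose $L_j\geq1$ with $|\{t\in[0,1]:K_j(t)>L_j\}|\leq2^{-j}$. By the Borel--Cantelli lemma, applied for each fixed $u$, we have $\sup_jK_j(\lambda_jp)/L_j<\infty$ for almost every $p$.

For $j<i$ and $w>0$,
\[
\frac{M_i(p,S_iw)}{M_j(p,w)}\leq\frac{c_i}{c_j}\,S_i^{a_i}K_i(\lambda_ip)K_j(\lambda_jp).
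\]
For $w\leq1$ this holds because $a_i\geq a_{j+1}$. For $w\geq1$, periodicity bounds the left side by $3S_ic_i/c_j$, which is smaller. It remains to choose $c_i$ inductively with
\[
c_iS_i^{a_i}L_i\leq2^{-i}\min_{j<i}c_j/L_j.\qedhere
\]
\end{proof}

From now on $d$ is the singular metric \eqref{e:sum} with these measures and weights, and $X=X_d$. It satisfies (1)--(3) of Theorem \ref{t:A} by Theorems \ref{t:C} and \ref{t:Mink}. We call $z=(p,v,y)$ \textit{good} if $p$ has the properties in Lemma \ref{l:weights}.

\subsection{The measure of balls and diamonds}

\begin{prop}\label{p:dim}
At every good point $z$ we have $\mm(B(z,r))=r^{D+o(1)}$, and $X$ has dimension $D$ at $z$. If $E$ is measurable, then $\mm(E\cap B(z,r))=r^{D+o(1)}$ for almost every $z\in E$.
\end{prop}

\begin{proof}
Let $w=\max(|\Delta u|,|\Delta x|)$. Then $|\lambda_jp'-\lambda_jp|\leq S_jw$. The first term of \eqref{e:sum} and \eqref{e:doubling} give a lower bound for $d$, and Lemma \ref{l:weights}(3) gives an upper bound:
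\begin{equation}\label{e:twosided}
\kappa_0M_1(p,|\Delta x|)\leq d(p,p')\leq(1+C_p)M_1(p,w).
\end{equation}
Fix a small $\ve>0$. By Lemma \ref{l:weights}(1), for small $r$ the ball $B(z,r)$ contains the box
\[
\{|\Delta u|,|\Delta v|,|\Delta y|_\infty\leq r/(4n),\ |\Delta x|\leq r^{1/\beta+\ve}\},
\]
and it is contained in the box $\{|\Delta u|,|\Delta v|,|\Delta y|_\infty\leq r,\ |\Delta x|\leq r^{1/\beta-\ve}\}$. This gives the measure of the ball. The statement about $E$ follows from Saks' strong density theorem \cite{Sa}: almost every point of $E$ is a density point with respect to boxes with sides parallel to the axes.

Let $\gamma$ be a timelike geodesic with $\gamma_0=z$. Then $\zeta(\gamma_{-r},z)=\zeta(z,\gamma_r)=r\xi$ for a fixed $\xi\in\operatorname{int}\calC$. Replacing $z$ by $z'$ changes these vectors by at most $\dist(z,z')$. So, with $c$ depending on $\gamma$,
\begin{equation}\label{e:inner}
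z'\in B(z,cr)\ \Longrightarrow\ \gamma_{-r}\ll z'\ll\gamma_r.
\end{equation}
By \eqref{e:twosided}, $d(p_{-r},p_r)=o(r)$, so $T(\gamma_r)-T(\gamma_{-r})\leq Cr$. Now \eqref{e:time} gives $J(\gamma_{-r},\gamma_r)\subseteq B(z,Cr)$. Hence the dimension at $z$ is $D$.
\end{proof}

\section{Non-integer dimension implies pure unrectifiability}\label{s:unrect}

\subsection{Main result}

\begin{prop}\label{p:unrect}
$X$ is purely unrectifiable.
\end{prop}

We use the following consequence of Lebesgue's density and differentiation theorems. Let $g$ be non-decreasing on a compact set $A\subseteq\R$. Then for almost every $s\in A$ there are $C$ and $r_i\downarrow0$ such that
\begin{equation}\label{e:monotone}
s\pm r_i\in A\qquad\text{and}\qquad g(s+r_i)-g(s-r_i)\leq Cr_i.
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:unrect}]
Suppose $\vp\colon E\to\R^{k+1}$ is a causal chart with $\mm(E)>0$. By Lusin's theorem and further restriction, we may assume that $E$ is compact and consists of good points, that $\vp$ is continuous, and that $\vp_\#(\mm|_E)$ has a bounded density $\rho$. We show that $D=k+1$, which is impossible.

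\smallskip
\noindent\textbf{Claim 1:} $D\geq k+1$.

Let $\xi=(1,1,0)\in\M$. By Fubini's theorem, some timelike geodesic $s\mapsto z_0+s\xi$ spends a positive amount of time at points $z\in E$ where $\mm(E\cap B(z,r))=r^{D+o(1)}$. By \eqref{e:chart2}, $\vp^0$ is non-decreasing on the part of this geodesic in $E$. So \eqref{e:monotone} gives such a point $z$ and $r_i\downarrow0$ with
\[
z\pm r_i\xi\in E,\qquad\vp^0(z+r_i\xi)-\vp^0(z-r_i\xi)\leq Cr_i.
\]
By \eqref{e:inner} and \eqref{e:chart2}, $\vp$ maps $E\cap B(z,cr_i)$ into a ball of radius $Cr_i$. Since $\rho$ is bounded, $\mm(E\cap B(z,cr_i))\leq Cr_i^{k+1}$. This proves the claim.

\smallskip
\noindent\textbf{Claim 2:} $D\leq k+1$.

On the compact set $\vp(E)$ define $g(\omega)=\max\{T(z):z\in E,\ \vp(z)=\omega\}$. By \eqref{e:chart1}, $g$ is non-decreasing in the direction $e_0=(1,0)$. By Fubini's theorem and \eqref{e:monotone}, there are a Lebesgue point $\omega\in\vp(E)$ of $\rho$, with $\rho(\omega)>0$, and $r_i\downarrow0$ such that
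\[
\omega\pm r_ie_0\in\vp(E),\qquad g(\omega+r_ie_0)-g(\omega-r_ie_0)\leq Cr_i.
\]
Let $z_i^\pm$ attain $g(\omega\pm r_ie_0)$, and fix $z\in E$ with $\vp(z)=\omega$. If $c$ is small in terms of $L$, then \eqref{e:chart1} shows that
\[
\{z'\in E:|\vp(z')-\omega|\leq cr_i\}\subseteq J(z_i^-,z_i^+).
\]
This diamond contains $z$, so by \eqref{e:time} it lies in $B(z,Cr_i)$. Therefore $\mm(B(z,Cr_i))\geq cr_i^{k+1}$, and Proposition \ref{p:dim} proves the claim.
\end{proof}

\section{Blow-ups}\label{s:blow}

\subsection{Main result}

Geodesics in $X$ are unique. The next proposition shows that this uniqueness is lost in every limit of small diamonds at a good point.

\begin{prop}\label{p:branch}
There is $\ve_0=\ve_0(\beta)>0$ with the following property. Let $z$ be good, $z_k^+\gg z$ and $\tau_k=\tau(z,z_k^+)\to0$. For large $k$ there are points $m_1,m_2,z',z''\in J(z,z_k^+)$ such that, for $i=1,2$,
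\[
\tau(z,m_i)=\tfrac14\tau_k,\qquad \tau(m_i,z')=(\tfrac14-o(1))\tau_k,\qquad\tau(z,z')=\tfrac12\tau_k,
\]
and $|\tau(m_1,z'')-\tau(m_2,z'')|\geq\ve_0\tau_k$.
\end{prop}

This finishes the proof of Theorem \ref{t:A}. Indeed, (4) and (5) are Propositions \ref{p:dim} and \ref{p:unrect}. For (6), suppose $h_k$ is as in Definition \ref{d:blowup}. Along a subsequence the images of the five points converge in $K$. The limits of $m_1$ and $m_2$ are both the midpoint of the timelike segment between the limits of $z$ and $z'$, so they coincide. This contradicts the last inequality.

\subsection{Adapted coordinates}

We drop the index $k$. Write $z=(p,v_0,y_0)$, $p=(u_0,x_0)$ and $z^+=(p^+,v^+,y^+)$. Let $\zeta(z,z^+)=(a,b_0,\eta)$, and let $\sigma$ be the slope of $[p,p^+]$. Put
\[
b=b_0-\frac{|\eta|^2}{2a},\qquad \sigma_j=s_j-\sigma,\qquad F=\sum_{\sigma_j\leq0}c_jF_j\circ\lambda_j-\sum_{\sigma_j>0}c_jF_j\circ\lambda_j,
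\]
where the $F_j$ are normalized by $F_j(0)=0$. Then $\tau(z,z^+)^2=2ab$.

We only use points with $y=y_0+(u-u_0)\eta/a$. On them we take the coordinates
\[
\bar u=u-u_0,\qquad \bar x=x-x_0-\sigma\bar u,\qquad \bar v=v-v_0-\frac{|\eta|^2}{2a^2}\bar u-F(u,x)+F(p).
\]
Two such points with $\Delta\bar u>0$ are causally related exactly when $\Delta\bar v\geq A$, and then
\begin{equation}\label{e:tauA}
\tau^2=2\Delta\bar u\,(\Delta\bar v-A),\qquad A=d-\Delta F.
\end{equation}

We have $\lambda_j=\lambda_jp+\bar x-\sigma_j\bar u$. So along a segment $[p',p'']$ of slope $\bar\sigma=\Delta\bar x/\Delta\bar u$, the increment of $\lambda_j$ is $(\bar\sigma-\sigma_j)\Delta\bar u$. Consequently
\begin{equation}\label{e:A}
A(p',p'')=2\sum c_j\,\nu_j([\lambda_jp',\lambda_jp'']),
\end{equation}
where the sum runs over the $j$ with $0<\sigma_j<\bar\sigma$ or $\bar\sigma<\sigma_j\leq0$. In particular $A=0$ on segments of slope $0$. Thus $z=(0,0,0)$ and $z^+=(a,0,b)$.

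\subsection{A window of cheap directions}

For $\theta>0$ let
\[
\Phi(\theta)=\sum_{|\sigma_j|<\theta}M_j(p,2a\theta).
\]
This function is finite and non-decreasing. It tends to $0$ as $\theta\to0$ and to $\infty$ as $\theta\to\infty$. Fix $\theta$ with
\begin{equation}\label{e:theta}
\Phi(\theta)\leq b/100<\Phi(2\theta).
\end{equation}
By \eqref{e:A}, a segment in $[0,a]\times[-a\theta,a\theta]$ with $|\bar\sigma|\leq\theta$ satisfies
\begin{equation}\label{e:cheap}
A\leq2\Phi(\theta)\leq b/50.
\end{equation}

Let $j^+$ be the least index with $\sigma_j\in(\theta/4,3\theta/4)$, and $j^-$ the least with $-\sigma_j\in(\theta/4,3\theta/4)$. We assume $j^+>j^-$; in the other case one changes the sign of $\bar x$ in all the points below.

\begin{lem}\label{l:window}
As $k\to\infty$, we have $\sum_{\theta/4<\sigma_j<3\theta/4}M_j(p,2a\theta)=o(b)$.
\end{lem}

\begin{proof}
Put $w=2a\theta$. By \eqref{e:theta}, $M_{j^-}(p,w)\leq b$. So the sum is at most
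\[
b\sum_{i\geq j^+}R_i(p,w).
\]
By Lemma \ref{l:weights}, the last series is small if $j^+$ is large or $w$ is small. If the lemma fails, then along a subsequence $j^+$ is bounded and $w$ is bounded below. Then $j^-$ is bounded too, and so is $\theta\leq2(s_{j^+}-s_{j^-})$. Hence $a=w/(2\theta)$ and $b\geq M_{j^-}(p,w)$ are both bounded below. This contradicts $\tau_k\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{p:branch}}

In the coordinates $(\bar u,\bar x)$ let
\[
p_1=(a/4,\ a\theta/16),\qquad p_2=(a/4,\ 3a\theta/16),\qquad p'=(a/2,\ a\theta/4).
\]
Define
\[
m_i=(p_i,\ A(p,p_i)+b/4),\qquad z'=(p',\ A(p,p')+b/2).
\]
By \eqref{e:tauA}, $\tau(z,m_i)=\tau_k/4$ and $\tau(z,z')=\tau_k/2$. By \eqref{e:cheap}, $z'\ll z^+$.

For the pair $(m_i,z')$ we have $\Delta\bar v-A=b/4-e_i$, where
\[
e_i=d(p,p_i)+d(p_i,p')-d(p,p').
\]
The broken line $p,p_i,p'$ has slopes $\theta/4$ and $3\theta/4$. So $\lambda_j$ is monotone along it unless $\theta/4<\sigma_j<3\theta/4$. Each such $j$ contributes at most $2M_j(p,2a\theta)$ to $e_i$. By Lemma \ref{l:window}, $e_i=o(b)$, and so $\tau(m_i,z')=(\frac14-o(1))\tau_k$.

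It remains to separate $m_1$ from $m_2$. Let
\[
p_i''=p_i+(a/32,0),\qquad z_i''=(p_i'',\ \bar v(m_i)+b/32).
\]
Then $\tau(m_i,z_i'')=\tau_k/32$, and $z_i''\ll z^+$ by \eqref{e:cheap}. The segments $[p_1,p_2'']$ and $[p_2,p_1'']$ have slopes $4\theta$ and $-4\theta$.

If $0<\sigma_j<2\theta$, then $\lambda_j$ maps the first segment to an interval of length at least $a\theta/16$, contained in $[\lambda_jp-4a\theta,\lambda_jp+4a\theta]$. If $-2\theta<\sigma_j\leq0$, the same is true of the second segment. So \eqref{e:A}, \eqref{e:doubling} and \eqref{e:theta} give
\[
A(p_1,p_2'')+A(p_2,p_1'')\geq2\kappa_0\Phi(2\theta)\geq\kappa_0b/50.
\]
The increments of $\bar v$ for the pairs $(m_1,z_2'')$ and $(m_2,z_1'')$ add up to $b/16$. For one of these pairs, say the first, we therefore have
\[
\Delta\bar v-A\leq b/32-\kappa_0b/100.
\]
By \eqref{e:tauA}, $\tau(m_1,z_2'')\leq(1/32-\ve_0)\tau_k$, with $\ve_0>0$ depending only on $\kappa_0$. We take $z''=z_2''$. \qed

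\section{An example with two dimensions}\label{s:example}

We end with the proof of Theorem \ref{t:B}. Let $d$ be the metric of Section \ref{s:dim}, and write $D'=n-1+1/\beta'$, so that $1<\beta'<\beta$. On $(-\infty,0)$ replace $\nu_1$ by the measure $\nu^\vartheta$ of exponent $\beta'$. Leave all other measures and all weights unchanged. The result is a singular metric $d'$, so $X_{d'}$ satisfies (1)--(3) by Theorems \ref{t:C} and \ref{t:Mink}.

Since $\lambda_1=x$, the metrics $d$ and $d'$ agree on $\{x>0\}$. So $X_{d'}$ has dimension $D$ almost everywhere on this set.

For almost every $p$ with $x<0$, the new first term satisfies $M_1'(p,w)=w^{\beta'+o(1)}$. The remaining terms satisfy
\[
\sum_{i\geq2}M_i(p,S_iw)\leq C_pM_1(p,w)=w^{\beta+o(1)},
\]
which is much smaller. Hence \eqref{e:twosided} holds near $p$ for $d'$, with $M_1'$ in place of $M_1$ and with other constants. The proof of Proposition \ref{p:dim} now gives dimension $D'$ almost everywhere on $\{x<0\}$. \qed

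\appendix
\section{Table of selected notation}

\begin{itemize}
\item $\M$, $\calC$, $\|\cdot\|$ -- Minkowski space of dimension $n-1$, its future cone and its norm.
\item $\zeta$, $\dist$, $T$, $\gamma_t$ -- Displacement, background metric, time function and geodesics of $X_d$; Section \ref{s:prelim}.
\item $z+\xi$ -- Translation within a leaf; Section \ref{s:leaves}.
\item $s_j$, $\lambda_j$, $S_j$, $\nu_j$, $F_j$, $c_j$ -- The data of a singular metric; Section \ref{s:Mink}.
\item $M_j$, $R_i$, good point -- Section \ref{s:dim}.
\end{itemize}

\begin{thebibliography}{BBC+24}

\bibitem[AGS14]{AGS} L. Ambrosio, N. Gigli and G. Savar\'e. Metric measure spaces with Riemannian Ricci curvature bounded from below. \textit{Duke Math. J.} 163, 2014.

\bibitem[BBC+24]{Oct} T. Beran, M. Braun, M. Calisti, N. Gigli, R. J. McCann, A. Ohanyan, F. Rott and C. S\"amann. A nonlinear d'Alembert comparison theorem and causal differential calculus on metric measure spacetimes. arXiv:2408.15968.

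\bibitem[Bra23]{Br} M. Braun. R\'enyi's entropy on Lorentzian spaces. Timelike curvature-dimension conditions. \textit{J. Math. Pures Appl.} 177, 2023.

\bibitem[BO24]{BO} M. Braun and S. Ohta. Optimal transport and timelike lower Ricci curvature bounds on Finsler spacetimes. \textit{Trans. Amer. Math. Soc.} 377, 2024.

\bibitem[BS20]{BS} E. Bru\`e and D. Semola. Constancy of the dimension for $\RCD(K,N)$ spaces via regularity of Lagrangian flows. \textit{Comm. Pure Appl. Math.} 73, 2020.

\bibitem[Bus76]{Bu} H. Busemann. Problem IV: Desarguesian spaces. \textit{Proc. Sympos. Pure Math.} 28, 1976.

\bibitem[CM24]{CM} F. Cavalletti and A. Mondino. Optimal transport in Lorentzian synthetic spaces, synthetic timelike Ricci curvature lower bounds and applications. \textit{Camb. J. Math.} 12, 2024.

\bibitem[ChC87]{ChCr} Y. Chabrillac and J.-P. Crouzeix. Continuity and differentiability properties of monotone real functions of several real variables. \textit{Math. Programming Stud.} 30, 1987.

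\bibitem[CC00]{CC} J. Cheeger and T. H. Colding. On the structure of spaces with Ricci curvature bounded below. III. \textit{J. Differential Geom.} 54, 2000.

\bibitem[CMS01]{CMS} D. Cordero-Erausquin, R. J. McCann and M. Schmuckenschl\"ager. A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb. \textit{Invent. Math.} 146, 2001.

\bibitem[DMR17]{DMR} G. De Philippis, A. Marchese and F. Rindler. On a conjecture of Cheeger. In \textit{Measure Theory in Non-Smooth Spaces}. De Gruyter, 2017.

\bibitem[Eis29]{Ei} L. P. Eisenhart. Dynamical trajectories and geodesics. \textit{Ann. of Math.} 30, 1929.

\bibitem[Gig12]{Gi12} N. Gigli. Optimal maps in non branching spaces with Ricci curvature bounded from below. \textit{Geom. Funct. Anal.} 22, 2012.

\bibitem[Gig15]{Gi15} N. Gigli. On the differential structure of metric measure spaces and applications. \textit{Mem. Amer. Math. Soc.} 236, 2015.

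\bibitem[GMR15]{GMR} N. Gigli, A. Mondino and T. Rajala. Euclidean spaces as weak tangents of infinitesimally Hilbertian metric measure spaces with Ricci curvature bounded below. \textit{J. Reine Angew. Math.} 705, 2015.

\bibitem[GP21]{GP} N. Gigli and E. Pasqualetto. Behaviour of the reference measure on RCD spaces under charts. \textit{Comm. Anal. Geom.} 29, 2021.

\bibitem[KM18]{KM} M. Kell and A. Mondino. On the volume measure of non-smooth spaces with Ricci curvature bounded below. \textit{Ann. Sc. Norm. Super. Pisa} 18, 2018.

\bibitem[KS18]{KS} M. Kunzinger and C. S\"amann. Lorentzian length spaces. \textit{Ann. Global Anal. Geom.} 54, 2018.

\bibitem[Li26]{Li} S. Li. The measure contraction property and rectifiability. arXiv:2610.39083.

\bibitem[LV09]{LV} J. Lott and C. Villani. Ricci curvature for metric-measure spaces via optimal transport. \textit{Ann. of Math.} 169, 2009.

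\bibitem[Mag22]{Ma} M. Magnabosco. Example of an highly branching CD space. \textit{J. Geom. Anal.} 32, 2022.

\bibitem[McC20]{Mc} R. J. McCann. Displacement convexity of Boltzmann's entropy characterizes the strong energy condition from general relativity. \textit{Camb. J. Math.} 8, 2020.

\bibitem[McS22]{McS} R. J. McCann and C. S\"amann. A Lorentzian analog for Hausdorff dimension and measure. \textit{Pure Appl. Anal.} 4, 2022.

\bibitem[Min07]{Mi} E. Minguzzi. Eisenhart's theorem and the causal simplicity of Eisenhart's spacetime. \textit{Classical Quantum Gravity} 24, 2007.

\bibitem[MiS24]{MiS} E. Minguzzi and S. Suhr. Lorentzian metric spaces and their Gromov--Hausdorff convergence. \textit{Lett. Math. Phys.} 114, 2024.

\bibitem[MN19]{MN} A. Mondino and A. Naber. Structure theory of metric measure spaces with lower Ricci curvature bounds. \textit{J. Eur. Math. Soc.} 21, 2019.

\bibitem[MoS25]{MoS} A. Mondino and C. S\"amann. Lorentzian Gromov--Hausdorff convergence and pre-compactness. arXiv:2504.10380.

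\bibitem[MSu23]{MSu} A. Mondino and S. Suhr. An optimal transport formulation of the Einstein equations of general relativity. \textit{J. Eur. Math. Soc.} 25, 2023.

\bibitem[PW22]{PW} J. Pan and G. Wei. Examples of Ricci limit spaces with non-integer Hausdorff dimension. \textit{Geom. Funct. Anal.} 32, 2022.

\bibitem[Pog79]{Po} A. V. Pogorelov. \textit{Hilbert's Fourth Problem}. Winston and Sons, 1979.

\bibitem[Ryb26]{Ry} V. Ryborz. Infinitesimal Minkowskianity for manifolds with continuous Lorentzian metrics. arXiv:2604.22420.

\bibitem[Sak37]{Sa} S. Saks. \textit{Theory of the Integral}. Second edition, 1937.

\bibitem[SV69]{SV} J. Serrin and D. E. Varberg. A general chain rule for derivatives and the change of variables formula for the Lebesgue integral. \textit{Amer. Math. Monthly} 76, 1969.

\bibitem[Stu06]{St} K.-T. Sturm. On the geometry of metric measure spaces. I, II. \textit{Acta Math.} 196, 2006.

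\bibitem[Vil09]{Vi} C. Villani. \textit{Optimal Transport: Old and New}. Springer, 2009.

\end{thebibliography}

\end{document}
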